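\documentclass[11pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\KG}{\operatorname{KG}}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}

\title{Fundamental Groups of Punctured Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

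\begin{document}

\begin{abstract}
We prove Grothendieck's finiteness conjecture for local fundamental groups (SGA~2, XIII, 3.1). Let $A$ be a complete local ring with algebraically closed residue field of characteristic exponent $p$. If the irreducible components of $\Spec A$ have dimension at least $2$ and the punctured spectrum is connected, then its \'etale fundamental group is topologically finitely generated, and the maximal prime-to-$p$ quotient is finitely presented. More generally, we determine exactly which connected open subsets of $\Spec A$ have finitely generated fundamental group. For normal $A$, we bound the number of generators by the Milnor number of a curve section.

We then show that the restriction to the prime-to-$p$ quotient is necessary. In every positive characteristic there is a normal surface singularity whose local fundamental group is not finitely presented.
\end{abstract}

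\maketitle

\section{Introduction}

The connectedness theorems of local algebra describe $\pi_0$ of open subsets of a local scheme. Hartshorne \cite{hartshorne} proved that the spectrum of a local $S_2$-ring stays connected when a closed subset of codimension at least $2$ is removed. Hochster and Huneke \cite{hochster} characterized this property by the indecomposability of the canonical module, and Xie \cite[Thm.~1.1, Thm.~1.2]{xie} derived such criteria from a decomposition theorem for coherent $S_2$-sheaves. For sections of a complete local ring by few equations, the basic result is Grothendieck's connectedness theorem \cite[XIII, Thm.~2.1]{sga2}.

In the next section of the same expos\'e, Grothendieck passes from $\pi_0$ to $\pi_1$. The link of a complex singularity is a finite polyhedron, so its fundamental group is finitely presented. Grothendieck conjectured the following algebraic counterpart \cite[XIII, Conj.~3.1]{sga2}, which is our main result.

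\begin{theorem}\label{intro_main}
Let $(A,\fm,k)$ be a complete local ring, with $k$ algebraically closed of characteristic exponent $p$. Assume that every irreducible component of $\Spec A$ has dimension at least $2$ and that $U:=\Spec A\setminus\{\fm\}$ is connected. Then
\begin{enumerate}
\item[(a)] $\pi_1(U)$ is topologically finitely generated;
\item[(b)] its maximal prime-to-$p$ quotient $\pi_1(U)^{(p')}$ is finitely presented.
\end{enumerate}
\end{theorem}

Following Mumford \cite{mumford}, the prime-to-$p$ quotient has been studied through resolution of singularities, by Grothendieck and Murre \cite{murre}, Mich\`ele Raynaud \cite{raynaud}, and Cutkosky and Srinivasan \cite{cutkosky}. The difficulty in (a) is that a cover of $U$ may be wildly ramified along the exceptional divisors. Gabber proved that the punctured spectrum of a normal surface singularity has only finitely many $G$-torsors for each finite group $G$ \cite[XXI, \S1]{gabber}. Suzuki \cite[Thm.~1.2]{suzuki} proved that the maximal pro-nilpotent quotient of $\pi_1(U)$ is finitely generated.

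Part (b) holds for every connected open subset of $\Spec A$; see Theorem~\ref{presentation}. Part (a) is a case of the following criterion, which depends only on the points of codimension $1$.

\begin{theorem}\label{intro_criterion}
Let $A$ be a complete local ring with algebraically closed residue field, and let $U\subseteq\Spec A$ be a connected open subset. The following are equivalent:
\begin{enumerate}
\item[(a)] $\pi_1(U)$ is topologically finitely generated;
\item[(b)] for every irreducible component $X_i$ of $\Spec A$ that meets $U$, each codimension-$1$ point of $X_i$ outside $U$ has residue characteristic $0$.
\end{enumerate}
\end{theorem}

For complements of codimension at least $2$, we may weaken the hypotheses on $A$.

\begin{corollary}\label{intro_henselian}
Let $A$ be an excellent strictly henselian local ring, and let $Z\subseteq\Spec A$ be a closed subset that has codimension at least $2$ in every irreducible component. Then each connected component of $\Spec A\setminus Z$ has topologically finitely generated fundamental group.
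\end{corollary}

For example, $Z$ may be the singular locus of a normal ring, or the non-$S_2$ locus of an equidimensional unmixed ring.

These results come from a theorem on Galois groups. Let $A$ be a complete normal local domain of dimension $d$ with algebraically closed residue field $k$, and let $\Sigma$ be a finite set of height-one primes. Write $G_\Sigma(A)$ for the Galois group of the maximal Galois extension of $\Frac A$ that is tame at $\Sigma$ and unramified at all other height-one primes. No condition is imposed along exceptional divisors.

For $d\ge2$, call a local homomorphism $(R,\fn)\to A$ \emph{adapted to $\Sigma$} if
\begin{itemize}
\item $R$ is complete and regular of dimension $d-1$, with the same residue field $k$;
\item $A/\fn A$ is one-dimensional and generically reduced;
\item no prime of $\Sigma$ is contained in a minimal prime of $\fn A$.
\end{itemize}
Then $A/\fq$ is a finite extension of $R$ for each $\fq\in\Sigma$, and we set $\deg_R\Sigma:=\sum_{\fq\in\Sigma}\rk_R(A/\fq)$. If the curve $C:=(A/\fn A)_{\mathrm{red}}$ has $b$ branches and colength $\delta$ in its normalization, its \emph{Milnor number} is $\mu(C):=2\delta-b+1$.

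\begin{theorem}\label{intro_tame}
The group $G_\Sigma(A)$ is topologically finitely generated. If $R\to A$ is adapted to $\Sigma$, then it is topologically generated by $\mu(C)+\deg_R\Sigma$ elements.
\end{theorem}

The proof extends all covers of $\Spec A$ to covers of a single projective curve over $R$, in such a way that they become tame on the generic fiber. The extension uses the Katz--Gabber theorem \cite{katz} and formal patching, as developed by Harbater \cite{harbater}. This way of compactifying a cover of a formal germ is known for curves over a discrete valuation ring; see in particular Sa\"idi \cite{saidi1,saidi2,saidi3}. Our observation is that, because the construction is functorial, the compactified base does not depend on the cover. Grothendieck's theorem on tame covers of curves then bounds the number of generators.

Finally, we consider relations. Fundamental groups of proper varieties over an algebraically closed field are finitely presented, by Esnault, Shusterman and Srinivas \cite{ess} and Lara, Srinivas and Stix \cite{lss}. The local analogue is false.

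\begin{theorem}\label{intro_example}
Let $k$ be an algebraically closed field of characteristic $p>0$. There is a complete normal local $k$-algebra of dimension $2$, with residue field $k$ and punctured spectrum $U$, such that $H^2(\pi_1(U),\FF_p)$ is infinite. In particular, $\pi_1(U)$ is not finitely presented.
\end{theorem}

The ring is an explicit Kummer cover of a cusp singularity; see Section~\ref{example_section}.

\subsection{Notation}
Local rings are Noetherian and connected schemes are nonempty. The letter $p$ denotes the characteristic exponent of the residue field $k$, and $k(x)$ is the residue field at a point $x$. We omit base points. Generation and presentation of profinite groups are meant topologically. By compactness, a profinite group is generated by $n$ elements as soon as all its finite quotients are. Cohomology of schemes is \'etale cohomology.

\section{Tame extensions and presentations}

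This section collects the facts on ramification, curves and profinite groups that we use.

\subsection{Ramification in codimension $1$}
Let $A$ be a complete normal local domain with fraction field $K$, and let $L/K$ be a finite Galois extension with group $G$. The integral closure $B$ of $A$ in $L$ is a complete normal local domain, finite over $A$. The \emph{inertia groups} over a prime $\fq$ of $A$ are the stabilizers in $G$ of the geometric points of $\Spec B$ over $\fq$. When $\fq$ has height one, $L/K$ is unramified at $\fq$ if and only if these groups are trivial, and tame at $\fq$ if and only if their order is invertible in $k(\fq)$. Both properties are stable under composita and under extension of discrete valuation rings.

\begin{lemma}\label{finite_extension}
Let $A\subseteq A'$ be a finite extension of complete normal local domains, and let $\Sigma'$ be the set of primes over $\Sigma$. If $G_{\Sigma'}(A')$ is finitely generated, then so is $G_\Sigma(A)$.
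\end{lemma}

\begin{proof}
By the stability just recalled, restriction defines a homomorphism $G_{\Sigma'}(A')\to G_\Sigma(A)$. Its image has index at most $[\Frac A':\Frac A]$.
\end{proof}

\subsection{Covers of curves}
Let $k$ be algebraically closed. A finite \'etale $k[t^{\pm1}]$-algebra is \emph{special} if it is tame at $t=\infty$ and, when $p>1$, its monodromy group has a unique Sylow $p$-subgroup.

\begin{theorem}[{Katz--Gabber \cite[Thm.~1.4.1]{katz}}]
Base change is an equivalence from the category of special $k[t^{\pm1}]$-algebras to the category of finite \'etale $k((t))$-algebras.
\end{theorem}

We fix a quasi-inverse $\KG$. For $n$ prime to $p$, it sends $k((t^{1/n}))$ to $k[t^{\pm1/n}]$.

\begin{theorem}[{Grothendieck \cite[XIII, Cor.~2.12]{sga1}}]\label{tame_curves}
Over an algebraically closed field, the tame fundamental group of the complement of $m\ge1$ points in a smooth projective connected curve of genus $g$ is generated by $2g+m-1$ elements.
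\end{theorem}

\subsection{Presentations and second cohomology}

\begin{theorem}[{Lubotzky \cite[Thm.~0.3]{lubotzky}}]\label{lubotzky}
A finitely generated profinite group $\pi$ is finitely presented if and only if there is a constant $c$ such that $\dim H^2(\pi,M)\le c\dim M$ for every prime $\ell$ and every finite continuous $\FF_\ell[\pi]$-module $M$.
\end{theorem}

Let $\widetilde U\to U$ be a pro-finite \'etale Galois cover with group $\pi$, and let $M$ be a finite $\pi$-module with $H^1(\widetilde U,M)=0$. The Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{hochschild}
0\to H^2(\pi,M)\to H^2(U,M)\to H^2(\widetilde U,M).
\end{equation}
This applies to $\pi=\pi_1(U)$ and any $M$. It also applies to $\pi=\pi_1(U)^{(p')}$ and $M$ of order prime to $p$, since the kernel of $\pi_1(U)\to\pi$ has no nontrivial finite quotient of order prime to $p$.

\section{Compactification and finite generation theorems}

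\subsection{Compactifying covers}
Let $(R,\fn,k)$ be a complete regular local ring with $k$ algebraically closed. Let $P:=\mathbb P^1_R$, with coordinates $t$ and $s=1/t$. Let $o$ be the closed point $(\fn,t)$ of $P$, and let $S:=R[[t]]$ be the complete local ring at $o$. Since $P$ is proper over $R$, every point of $P$ specializes to a closed point of $\mathbb P^1_k$.

\begin{proposition}\label{compactification}
There is a contravariant functor $B\mapsto Y_B$, from finite $S$-algebras that are \'etale over the prime $\fn S$ to finite $P$-schemes, with the following properties.
\begin{enumerate}
\item[(a)] $Y_B\times_P\Spec S\cong\Spec B$, naturally in $B$.
\item[(b)] $Y_B\to P$ is \'etale over a neighborhood of $\mathbb G_{m,k}$. Its restriction to $\mathbb G_{m,k}$ is the spectrum of $E_1:=\KG(B\otimes_Sk((t)))$.
\item[(c)] If $E_1\otimes_{k[t^{\pm1}]}k((s))\cong\prod_jk((s^{1/e_j}))$, then $Y_B\times_P\Spec R[[s]]\cong\coprod_j\Spec R[[s^{1/e_j}]]$. The $e_j$ are prime to $p$.
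\item[(d)] If $B$ is a normal local domain containing $S$, then $Y_B$ is normal and integral, of degree $\rk_SB$ over $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $R_n:=R/\fn^n$. Formal gluing \cite[Tag~05ES]{stacks} identifies coherent algebras on $\mathbb P^1_{R_n}$ with triples of finite algebras over
\[
R_n[[t]],\qquad R_n[t^{\pm1}],\qquad R_n[[s]],
\]
together with isomorphisms over $R_n((t))$ and $R_n((s))$. We construct such data functorially in $B$.

Over $R_n[[t]]$ take $B_n:=B/\fn^nB$. Since $R_n((t))=S_{\fn S}/\fn^nS_{\fn S}$, the algebra $B_n[1/t]$ is \'etale over $R_n((t))$. Over $R_n[t^{\pm1}]$ take the unique finite \'etale lift $E_n$ of $E_1$.

At infinity, consider the $R[[s]]$-algebras that are finite products of rings $R[[s^{1/e}]]$ with $e$ prime to $p$. Base change to $k((s))$ is an equivalence between these and the tame \'etale $k((s))$-algebras. Indeed, on both sides a morphism from the $e$-th to the $e'$-th Kummer extension exists only when $e\mid e'$, and is then specified by an element of $\mu_e(R)=\mu_e(k)$. Let $D$ correspond to $E_1\otimes k((s))$, and over $R_n[[s]]$ take $D/\fn^nD$.

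For $n=1$ the gluing isomorphisms are part of the construction. They lift uniquely to every $n$, because the algebras being compared are \'etale. We obtain a compatible system of coherent algebras on the $\mathbb P^1_{R_n}$. By Grothendieck's existence theorem \cite[Thm.~5.1.4]{ega3}, it comes from a coherent $\OO_P$-algebra $\mathcal B$, functorial in $B$. Set $Y_B:=\Spec_P\mathcal B$.

Properties (a) and (c) hold modulo every power of $\fn$, hence hold by completeness. At a closed point of $\mathbb G_{m,k}$, the algebra $\mathcal B$ is flat by the local criterion and has \'etale fiber. This gives (b).

In (d), the completed local rings of $Y_B$ at its closed points are $B$ or are regular, so $Y_B$ is normal. Each of them contains the corresponding local ring of $P$. Hence every connected component of $Y_B$ dominates $P$ and, being finite over $P$, contains a point over $o$. There is only one such point because $B$ is local. Thus $Y_B$ is integral, and its degree is given by (a).
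\end{proof}

\subsection{Galois groups of normal domains}
In this subsection $A$ is a complete normal local domain of dimension $d$, with fraction field $K$ and algebraically closed residue field $k$. The next two theorems prove Theorem~\ref{intro_tame}.

\begin{theorem}\label{milnor_bound}
Let $d\ge2$, let $R\to A$ be adapted to $\Sigma$, and set $C:=(A/\fn A)_{\mathrm{red}}$. Then $G_\Sigma(A)$ is generated by $\mu(C)+\deg_R\Sigma$ elements.
\end{theorem}

\begin{proof}
Let $\mathfrak p_1,\dots,\mathfrak p_b$ be the minimal primes of $\fn A$, and let $\prod_ik[[u_i]]$ be the normalization of $C$. For a large integer $n$ prime to $p$, the element $(u_1^n,\dots,u_b^n)$ lies in $C$. Lift it to $t\in\fm$. Then $S=R[[t]]\to A$ is finite, and it is injective because $\dim S=d$.

The primes of $A$ over $\fn S$ are the $\mathfrak p_i$. The ring $A_{\mathfrak p_i}$ has dimension $d-1$ and its maximal ideal is generated by $\fn$. So it is regular, and flat over $S_{\fn S}$. Its residue field $k((u_i))$ is separable over $k((t))$. Thus $A$ is \'etale over $\fn S$. Set $X:=Y_A$.

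Let $G=\Gal(L/K)$ be a finite quotient of $G_\Sigma(A)$, and let $B$ be the integral closure of $A$ in $L$. No prime of $\Sigma$ lies in $\mathfrak p_i$, so $B$ is \'etale over $A_{\mathfrak p_i}$ by purity of the branch locus \cite[X, Thm.~3.1]{sga1}. Hence $Y:=Y_B$ is defined. By Proposition~\ref{compactification}, $Y\to X$ is a finite morphism of degree $|G|$ between normal integral schemes, and $G$ acts faithfully on $Y$ over $X$.

Set $F:=\Frac R$. Both $X$ and $Y$ are \'etale over the section $t=1$ of $P$, and $R$ is strictly henselian. So the integral curves $X_F$ and $Y_F$ have smooth rational points, and are therefore geometrically integral. Let $\widetilde X$ and $\widetilde Y$ be the normalizations of $X_{\overline F}$ and $Y_{\overline F}$. Then
\[
\widetilde Y\longrightarrow\widetilde X
\]
is a Galois cover of smooth projective connected curves with group $G$.

We first bound its ramification. The stabilizer of a point of $\widetilde Y$ fixes its image in $Y(\overline F)$, so it suffices to examine the inertia groups of $Y\to X$ over a closed point $x$ of $X_F$. If $x$ specializes to a closed point that is not over $o$, then parts (b) and (c) of Proposition~\ref{compactification} apply. They show that $Y\to X$ is \'etale over $x$ unless $x$ lies over $s=0$, in which case it is tame. There are $b$ points over $s=0$, all $F$-rational, because $A\otimes_Sk((t))\cong k((t^{1/n}))^b$.

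Otherwise $x$ is the image of a height-one prime $\fq$ under the flat map $\Spec A\to X$. Since $Y\times_X\Spec A=\Spec B$, the inertia groups over $x$ and over $\fq$ agree. They are trivial unless $\fq\in\Sigma$. In that case their order is invertible in $F$, and $[k(x):F]\le\rk_R(A/\fq)$. Finally, $\widetilde X\to X_{\overline F}$ is bijective, because the normal curve $X_F$ is geometrically unibranch. Therefore $\widetilde Y\to\widetilde X$ is tame, and is \'etale outside a set of $m$ points, where
\begin{equation}\label{branch_bound}
1\le m\le b+\deg_R\Sigma .
\end{equation}

We next bound the genus $g$ of $\widetilde X$. The reduced closed fiber $\overline C$ of $X$ has complete local ring $C$ over $o$ and is smooth elsewhere. By Proposition~\ref{compactification}(b), its normalization consists of $b$ projective lines. Hence $\chi(\OO_{\overline C})=b-\delta$.

Let $V\subseteq F$ be the ring of the order valuation of $R$, and let $k'$ be its residue field. Let $X'$ be the schematic closure of $X_F$ in $X\otimes_RV$, which is flat over $V$. The scheme $X$ is flat over $R$ at all closed points that are not over $o$. So $X'_{k'}$ and $\overline C_{k'}$ agree outside one point, and $\OO_{X'_{k'}}\to\OO_{\overline C_{k'}}$ is surjective with kernel of finite length. It follows that
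\begin{equation}\label{genus_bound}
1-g\ \ge\ \chi(\OO_{X_F})\ =\ \chi(\OO_{X'_{k'}})\ \ge\ b-\delta .
\end{equation}

By Theorem~\ref{tame_curves}, \eqref{branch_bound} and \eqref{genus_bound}, the group $G$ is generated by
\[
2g+m-1\le2(\delta-b+1)+b+\deg_R\Sigma-1=\mu(C)+\deg_R\Sigma
\]
elements. This bound does not depend on $G$.
\end{proof}

\begin{theorem}\label{tame_generation}
For every finite set $\Sigma$ of height-one primes, $G_\Sigma(A)$ is finitely generated.
\end{theorem}

\begin{proof}
For $d\le1$ the group is procyclic, so assume $d\ge2$. We use the Cohen--Gabber theorem \cite[IV, Thm.~2.1.1]{gabber}: a reduced equidimensional complete local ring containing a field is finite and generically \'etale over a power series ring over its residue field.

Suppose that $A$ contains a field, and choose such a subring $k[[x_1,\dots,x_d]]$. Choose a nonzero element $h$ of this subring that lies in every $\fq\in\Sigma$ and such that the extension is \'etale after inverting $h$. After a change of coordinates, $h\notin(x_1,\dots,x_{d-1})$. Then $R:=k[[x_1,\dots,x_{d-1}]]$ is adapted to $\Sigma$, and Theorem~\ref{milnor_bound} applies.

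Now suppose that $A$ has mixed characteristic, so that it contains the Witt ring $W(k)$. For each minimal prime $\fq$ of $pA$, the largest perfect subfield of $k(\fq)$ is $k$. Indeed, a nonzero element having all $p$-power roots is a unit in the normalization of $A/\fq$, and is congruent to a constant modulo every power of the maximal ideal. So Epp's theorem \cite{epp}, \cite[Tag~09F9]{stacks} applies to $W(k)\subseteq A_\fq$: after a finite extension of $W(k)$ and normalization, all ramification indices equal $1$. Since $k$ is perfect, this persists under further finite extensions, and one extension works for all $\fq$. By Lemma~\ref{finite_extension}, we may thus assume that $A$ contains a complete discrete valuation ring $V$, with residue field $k$ and uniformizer $\varpi$, such that $A/\varpi A$ is reduced.

Let $\Sigma_0$ be the set of primes in $\Sigma$ that do not contain $\varpi$. For $\fq\in\Sigma_0$ we have $\dim A/(\fq,\varpi)=d-2$. We can therefore apply the preceding construction to $A/\varpi A$ and the images of these primes. Lifting the resulting parameters gives a map $R:=V[[x_1,\dots,x_{d-2}]]\to A$ adapted to $\Sigma_0$. Set $N:=\mu(C)+\deg_R\Sigma_0$.

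Let $\Gal(L/K)$ be a finite quotient of $G_\Sigma(A)$. Choose $n$ prime to $p$ and divisible by the ramification indices at the primes of $\Sigma\setminus\Sigma_0$. Set $V':=V[\varpi^{1/n}]$ and $A':=A\otimes_VV'$. The local ring $A'$ is normal, because $A'[1/\varpi]$ is normal and $A'/\varpi^{1/n}A'=A/\varpi A$ is reduced. Its fraction field $K'$ is cyclic over $K$. By Abhyankar's lemma, $LK'/K'$ is unramified at all height-one primes not over $\Sigma_0$. The map $R\otimes_VV'\to A'$ is adapted to the set of primes over $\Sigma_0$, with the same curve $C$ and the same degree. By Theorem~\ref{milnor_bound}, $\Gal(LK'/K')$ is generated by $N$ elements. It is a normal subgroup of $\Gal(L/K)$ with cyclic quotient, so $\Gal(L/K)$ is generated by $N+1$ elements.
\end{proof}

\subsection{Open subsets and connectedness in codimension $1$}
To remove the normality hypothesis, we use a quantitative form of Grothendieck's descent argument \cite[IX, \S5]{sga1}.

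\begin{lemma}\label{descent}
Let $U$ be a connected Noetherian scheme, and let $U'\to U$ be finite and surjective. Let $U_1,\dots,U_r$ be the connected components of $U'$, and let $n$ be the number of connected components of $U'\times_UU'$. Let $G$ be a finite quotient of $\pi_1(U)$ in which the image of $\pi_1(U_i)$ is generated by $d_i$ elements. Then $G$ is generated by $n+\sum_id_i$ elements.
\end{lemma}

\begin{proof}
Let $Y\to U$ be the corresponding connected $G$-torsor, and set $Y':=Y\times_UU'$. Form the graph with vertex set $\pi_0(Y')$ and oriented edge set $\pi_0(Y'\times_YY')$. Each edge has a reverse. The graph is connected because $Y'\to Y$ is closed and surjective. The group $G$ acts with $r$ orbits of vertices and $n$ orbits of edges.

Choose a vertex $v_i$ over each $U_i$. Its stabilizer is conjugate to the image of $\pi_1(U_i)$. In each orbit of edges choose an edge $e$ starting at some $v_i$, and write its endpoint as $g_ev_j$. Let $H$ be generated by the $g_e$ and the stabilizers of the $v_i$. An edge starting at $hv_i$, with $h\in H$, has the form $hse$, where $e$ is a chosen edge and $s$ fixes $v_i$. Its endpoint therefore lies in some $Hv_j$. By connectedness, $\bigcup_jHv_j$ contains every vertex. Thus $Hv_1=Gv_1$. Since $H$ contains the stabilizer of $v_1$, we get $H=G$.
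\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro_criterion}]
We may assume that $A$ is reduced. For each component $X_i$ meeting $U$, let $\Spec A_i$ be its normalization and let $U_i$ be the preimage of $U$. Let $\Sigma_i$ be the finite set of height-one primes of $A_i$ outside $U_i$. These are the primes over the codimension-$1$ points of $X_i$ outside $U$.

Assume (b). All ramification at $\Sigma_i$ is then tame, so $\pi_1(U_i)$ is a quotient of $G_{\Sigma_i}(A_i)$. Theorem~\ref{tame_generation} and Lemma~\ref{descent} give (a).

Conversely, suppose that some prime of $\Sigma_i$ has residue characteristic $p>0$, and let $v$ be its valuation. View $A_i$ as a factor of the normalization of $A$, and choose $0\ne g\in A_i$ with $gA_i\subseteq A$. By approximation in Krull domains \cite[Thm.~12.6]{matsumura}, there is $h_0\in\Frac A_i$ with $v(h_0)=-1-v(g)$ and no other poles. Then $h:=gh_0$ is a regular function on $U$ that vanishes outside $X_i$. It satisfies $v(h)=-1$ and $ph\in A_i$.

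For $\gamma\in A^\times$, consider the finite flat cover of $U$ given by
\[
z_\gamma^p-z_\gamma=\gamma^ph .
\]
At a point where it is not \'etale we have $pz_\gamma^{p-1}=1$, and hence $p(p\gamma^ph)^{p-1}=(1-p)^{p-1}$. This is impossible where $h=0$. It is also impossible on $X_i$, since the difference of the two sides is a unit of $A_i$. So the cover is \'etale. As $v(z_\gamma)=-1/p$, it is totally ramified at $v$, and thus connected.

Suppose that the covers for $\gamma$ and $\gamma'$ are isomorphic, and regard $z_\gamma$ and $z_{\gamma'}$ as elements of one extension of $\Frac A_i$ of degree $p$. Set $\lambda:=\gamma/\gamma'$ and $u:=z_\gamma-\lambda z_{\gamma'}$. Since $v(p)\ge1$, we have
\[
u^p-u\equiv(\lambda-\lambda^p)z_{\gamma'}
\]
modulo elements of nonnegative valuation. If the residue of $\lambda$ in $k$ is not in $\FF_p$, this gives $v(u)=-1/p^2$, which is impossible. As $k^\times/\FF_p^\times$ is infinite, $\pi_1(U)$ has infinitely many open subgroups of index $p$. So it is not finitely generated.
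\end{proof}

In the situation of Theorem~\ref{intro_main}, no codimension-$1$ point of a component lies outside $U$. This proves Theorem~\ref{intro_main}(a).

\begin{proof}[Proof of Corollary~\ref{intro_henselian}]
By Lemma~\ref{descent}, we may assume that $A$ is a normal domain. Set $U:=\Spec A\setminus Z$. Write $\widehat A$ as a quotient of $\Lambda[[x_1,\dots,x_n]]$, where $\Lambda$ is a Cohen ring of $k$ (or $k$ itself if $p=1$). Extend $\Lambda$ to a Cohen ring $\Lambda'$ of $\overline k$, and let $A'$ be the corresponding quotient of $\Lambda'[[x_1,\dots,x_n]]$. Then $A\to A'$ is flat with Cohen--Macaulay fibers. Let $U'\subseteq\Spec A'$ be the preimage of $U$.

Let $B$ be the normalization of $A$ in a connected finite \'etale cover of $U$. The ring $B\otimes_AA'$ is $S_2$, and it is local because $k$ is separably closed. Its spectrum is therefore connected in codimension $1$ \cite{hartshorne}; see also \cite[Thm.~1.1]{xie}. The preimage of $Z$ has codimension at least $2$, so the cover remains connected over $U'$. Hence $U'$ is connected and $\pi_1(U')\to\pi_1(U)$ is surjective. The catenary local $S_2$-ring $A'$ is equidimensional, so $U'$ contains the codimension-$1$ points of every component. Now apply Theorem~\ref{intro_criterion}.
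\end{proof}

\section{Second cohomology and finite presentation}

\subsection{The prime-to-$p$ quotient}
As in \cite{ess}, we verify Lubotzky's criterion by bounding \'etale cohomology. By a \emph{$p'$-system} we mean a lisse $\FF_\ell$-sheaf, for some prime $\ell\ne p$, whose monodromy groups have order prime to $p$. Uniform bounds of the following kind were studied by Orgogozo \cite{orgogozo}. We prove the version we need, following Gabber's proof of his finiteness theorem \cite[XIII]{gabber}.

\begin{proposition}\label{betti}
Let $A$ be a complete local ring with algebraically closed residue field $k$, let $U\subseteq\Spec A$ be open, and let $i\ge0$. There is a constant $c$ such that $\dim H^i(U,M)\le c\rk M$ for every $p'$-system $M$ on $U$.
\end{proposition}

\begin{proof}
We call a cohomology group \emph{bounded} if it satisfies such an inequality with $c$ independent of $\ell$ and $M$. We may assume $\fm\notin U$.

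\emph{Step 1.} Let $V$ be smooth and separated of finite type over an algebraically closed field of characteristic exponent $p$. We show that the cohomology of $p'$-systems on $V$ is bounded, by the method of \cite{katz_betti}. Using a finite affine cover, we may assume that $V$ is affine and connected of dimension $n>0$. Then $H^i(V,M)=0$ for $i>n$.

For $i<n$, the group $H^i(V,M)$ injects into the cohomology of the geometric generic hyperplane section of $V$. This is weak Lefschetz for the perverse sheaf $Rj_*M[n]$, where $j$ is the inclusion of $V$ in its projective closure; here $Rj_*$ commutes with restriction to the generic hyperplane by smooth base change. That section does not depend on $M$, so these groups are bounded by induction on $n$. Finally, $\chi(V,M)=\rk M\cdot\chi(V)$ for $p'$-systems by Deligne's theorem \cite[Cor.~2.12]{illusie}. This bounds $H^n(V,M)$.

\emph{Step 2.} For $Y$ of finite type over $A$, let $j\colon Y_U\to Y$ be the inclusion of the preimage of $U$, and set
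\[
\Theta(Y):=R\Gamma\bigl(Y_k,(Rj_*M)|_{Y_k}\bigr).
\]
Thus $\Theta(\Spec A)=R\Gamma(U,M)$. Call $Y$ \emph{good} if it is regular and separated, $D:=Y\setminus Y_U$ is a strict normal crossings divisor, and $Y_k$ is set-theoretically a union of components of $D$. We show that $\Theta(Y)$ has bounded cohomology when $Y$ is good.

For a nonempty set $J$ of components of $Y_k$, let $D_J$ be their intersection. Let $D_J^\circ\subseteq D_J$ be the complement of all other components of $D$, which is smooth over $k$. Set $I_J:=\prod_{\ell\ne p}\mathbb Z_\ell(1)^J$. By Abhyankar's lemma and absolute purity \cite[XVI]{gabber}, the sheaf $R^bj_*M$ is lisse on $D_J^\circ$ with stalk $H^b(I_J,M)$. Its rank is at most $2^{|J|}\rk M$.

This sheaf is again a $p'$-system. Indeed, for $z\in D_J^\circ$ the field $k(z)$ contains $k$, so the tame fundamental group of $\Spec\OO^h_{Y,z}\setminus D$ is a direct product $I_J\times\Gal(k(z)^{\mathrm{sep}}/k(z))$. The second factor acts on $H^b(I_J,M)$ through its action on $M$.

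The same description of the stalks on the smaller strata shows that $(Rj_*M)|_{D_J}$ is the derived direct image of its restriction to $D_J^\circ$. By Step 1, its cohomology is bounded. The Mayer--Vietoris spectral sequence for the components of $Y_k$ now gives the claim.

\emph{Step 3.} The functor $\Theta$ satisfies descent for Zariski covers. By proper base change and cohomological descent, it also satisfies descent for proper surjections. It therefore satisfies descent for hypercovers in the $h$-topology; this is Gabber's hyper base change theorem \cite[XII$_{\mathrm A}$, XII$_{\mathrm B}$]{gabber}.

Gabber's weak local uniformization theorem \cite[VII, Thm.~1.1]{gabber} states that a Noetherian quasi-excellent scheme with a nowhere dense closed subset has a finite cover, in the topology of alterations, by regular schemes in which the preimage of that subset is a strict normal crossings divisor. Such a cover is an $h$-cover. Given $Y$ of finite type over $A$, apply this to each reduced irreducible component that meets $Y_U$, after blowing up the ideal generated by $\fm$. We obtain an $h$-cover of $Y$ by finitely many schemes, each of which is good or has empty preimage of $U$. On schemes of the second kind $\Theta$ vanishes.

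Hence $\Spec A$ has an $h$-hypercover $Y_\bullet$ whose terms are finite disjoint unions of such schemes. It does not depend on $M$. The spectral sequence
\[
E_1^{a,b}=H^b(\Theta(Y_a))\Longrightarrow H^{a+b}(U,M)
\]
and Step 2 finish the proof.
\end{proof}

The next theorem contains Theorem~\ref{intro_main}(b).

\begin{theorem}\label{presentation}
Let $A$ be a complete local ring with algebraically closed residue field, and let $U\subseteq\Spec A$ be a connected open subset. Then $\pi_1(U)^{(p')}$ is finitely presented.
\end{theorem}

\begin{proof}
Set $\pi:=\pi_1(U)^{(p')}$. Galois extensions of degree prime to $p$ are tame at every height-one prime. So $\pi$ is finitely generated, by Theorem~\ref{tame_generation} and Lemma~\ref{descent} applied to the normalization of $U$. Let $M$ be a finite $\FF_\ell[\pi]$-module. If $\ell=p$, then $H^2(\pi,M)=0$. Otherwise $\dim H^2(\pi,M)\le c\dim M$ by \eqref{hochschild} and Proposition~\ref{betti}. Now apply Theorem~\ref{lubotzky}.
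\end{proof}

\subsection{A local fundamental group that is not finitely presented}\label{example_section}
We now prove Theorem~\ref{intro_example}. We construct a class $\xi_U\in H^1(U,\OO_U)$ whose multiples by $\overline\FF_p$ give infinitely many Artin--Schreier classes in degree $2$, each of which vanishes on some finite \'etale cover.

\subsubsection{The singularity}
Let $k$ be algebraically closed of characteristic $p>0$. Fix a power $q\ge5$ of $p$, and write $\phi$ for the $q$-th power map. Set
\[
A_0:=k[[t_1,t_2,t]]/(t_1t_2t-t_1^4-t_2^4-t^4),\qquad x:=t_1/t,\qquad y:=t_2/t .
\]
Let $W_0$ be the blowup of the maximal ideal. One chart has equation $xy=t(1+x^4+y^4)$, and the other two are symmetric. So $W_0$ is regular, and $A_0$ is an isolated hypersurface singularity, hence normal. The exceptional divisor $E_0$ is a reduced triangle of lines. Since $\OO(-E_0)$ has degree $1$ on each side, the sides have self-intersection $-3$. Let $w_0$ be the vertex $x=y=t=0$. At $w_0$, the functions $x,y$ are regular parameters and $t$ is a unit times $xy$.

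Set
\[
\sigma:=x/y,\qquad\Phi:=1+\sigma+x^2y^{-3},\qquad\Psi:=1+\sigma^{-1}+x^{-3}y^2 .
\]
Let $K$ be obtained from $\Frac A_0$ by adjoining $\eta$ and $\theta$ with $\eta^{q-1}=\Phi$ and $\theta^{q-1}=\Psi$, and set $\xi:=\eta\theta$. Let $A$ and $W$ be the normalizations of $A_0$ and $W_0$ in $K$. The ring $A$ is our example. Its punctured spectrum is $U=W\setminus E$, where the Cartier divisor $E$ is the pullback of $E_0$. Fix a point $w\in W$ over $w_0$.

Let $U'\to U$ be a connected finite \'etale cover, possibly $U$ itself. We write $W'$ for the normalization of $W$ in $U'$, $j\colon U'\to W'$ for the inclusion, and $\mathcal I$ for the radical ideal sheaf of $W'\setminus U'$. There is an Artin--Schreier sequence
\begin{equation}\label{artin_schreier}
0\to j_!\FF_q\to\mathcal I\xrightarrow{\phi-1}\mathcal I\to0,
\end{equation}
whose connecting maps we denote by $\partial$.

For $w'\in W'$ over $w$, set $O_{w'}:=\OO^h_{W',w'}$, and let $T_{w'}$ be its punctured spectrum. Let $J_x$ be the set of elements of $O_{w'}[1/xy]$ with positive valuation at every height-one prime containing $x$. This is an ideal of $O_{w'}[1/y]$. Define $J_y\subseteq O_{w'}[1/x]$ symmetrically. The \v Cech complex gives
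\[
H^1(T_{w'},\mathcal I)=O_{w'}[1/xy]/(J_x+J_y).
\]
We write $[\xi]$ for the class of $\xi$. Normalize the valuations along $x=0$ and $y=0$ by $v_x(x)=v_y(y)=1$. Then
\begin{equation}\label{valuations}
v_x(\eta)=v_y(\theta)=0,\qquad v_y(\eta)=v_x(\theta)=v_x(\xi)=v_y(\xi)=-\tfrac3{q-1}>-1 .
\end{equation}

We have $H^2(W,\mathcal I)=0$, since the fibers of $W\to\Spec A$ have dimension at most $1$. Hence $[\xi]\in H^1(T_w,\mathcal I)=H^2_w(W,\mathcal I)$ lifts to a class $\widetilde\xi\in H^1(W\setminus\{w\},\mathcal I)$. Fix such a lift, and let $\xi_U\in H^1(U,\OO_U)$ be its restriction.

\subsubsection{Constructing \'etale covers}

\begin{lemma}\label{excision}
Let $Z'\subseteq W'$ be the set of points over $w$, and let $\Lambda$ be a finite abelian group. For every $i$, restriction is an isomorphism
\[
H^i(W'\setminus Z',j_!\Lambda)\cong\bigoplus_{w'\in Z'}H^i(T_{w'},j_!\Lambda).
\]
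\end{lemma}

\begin{proof}
The sheaf $j_!\Lambda$ vanishes on the closed fiber. So it has no cohomology on $W'$, by proper base change, and none on the strictly henselian schemes $\Spec O_{w'}$. By excision, both sides equal $H^{i+1}_{Z'}(W',j_!\Lambda)$.
\end{proof}

\begin{lemma}\label{roots}
For every $m$ prime to $p$, there is a connected finite \'etale cover $U'\to U$ such that $\sigma$ has an $m$-th root in $\Frac O_{w'}$ for every $w'$ over $w$.
\end{lemma}

\begin{proof}
Define integers by $n_0=1$, $n_1=-1$ and $n_{i+1}=3n_i-n_{i-1}$. Modulo $m$ this sequence is periodic; let $3l$ be a period. The cover of the triangle $E_0$ by a cycle of $3l$ lines $D_0,\dots,D_{3l-1}$ lifts to a finite \'etale cover $W_1\to W_0$ \cite[X, Thm.~2.1]{sga1}. Number the lines so that $D_0\cap D_1$ lies over $w_0$, with local equations $x$ for $D_0$ and $y$ for $D_1$.

Since $D_i^2=-3$, the divisor $D:=\sum n_iD_i$ has degree divisible by $m$ on every $D_i$. Its class in $H^2(W_1,\mu_m)\cong(\mathbb Z/m)^{3l}$ is therefore zero. By the Kummer sequence, there is a rational function $g$ on $W_1$ with $\operatorname{div}g\equiv D\pmod m$. Adjoining $g^{1/m}$ gives a cover that is \'etale over $W_0\setminus E_0$. At $D_0\cap D_1$, the function $g/\sigma$ is a unit times an $m$-th power, so it becomes an $m$-th power after henselization.

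Thus $\sigma$ has an $m$-th root at one point of this cover over $w_0$. In the Galois closure over $W_0$, it has one at every point over $w_0$. Take for $U'$ a connected component of the pullback of this Galois closure to $U$.
\end{proof}

\begin{proposition}\label{classes_die}
For every $\gamma\in\overline\FF_p$, the class $\partial(\gamma\xi_U)\in H^2(U,\FF_q)$ vanishes on a connected finite \'etale cover of $U$.
\end{proposition}

\begin{proof}
Choose $Q=q^e$ with $\gamma\in\FF_Q$, and set $N:=(Q-1)/(q-1)$. Let $U'$ be given by Lemma~\ref{roots} for $m=Q-1$. At each $w'\in Z'$, choose $\rho$ with $\rho^{Q-1}=\sigma$, and set
\[
\kappa:=\eta/\rho,\qquad\lambda:=\theta\rho .
\]
These lie in $O_{w'}[1/xy]$ and satisfy $\kappa\lambda=\xi$. By \eqref{valuations}, their valuations $v_x$ and $v_y$ are greater than $-1$. In particular,
\[
\lambda\sigma,\ \xi\sigma\in J_x,\qquad\kappa\sigma^{-1},\ \xi\sigma^{-1}\in J_y .
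\]
We have $\kappa^Q=\kappa\sigma^{-1}\Phi^N$ and $\lambda^Q=\lambda\sigma\Psi^N$. Since $N\equiv1\pmod p$, we also have $v_x(\Phi^N-1-\sigma)\ge2$ and $v_y(\Psi^N-1-\sigma^{-1})\ge2$. Therefore
\begin{equation}\label{frobenius}
\kappa^Q=\kappa+\kappa\sigma^{-1}+\alpha,\qquad
\lambda^Q=\lambda+\lambda\sigma+\beta,\qquad
\text{with }\alpha\in J_x,\ \beta\in J_y .
\end{equation}

By the first identity, the covers
\[
r^Q-r=\kappa\sigma^{-1}\ \text{ of }\Spec O_{w'}[1/x],\qquad
s^Q-s=\alpha\ \text{ of }\Spec O_{w'}[1/y]
\]
glue along $r+s=\kappa$ to an $\FF_Q$-torsor on $T_{w'}$. It has the section $r=0$ along $y=0$ and the section $s=0$ along $x=0$. So its class comes from $H^1(T_{w'},j_!\FF_Q)$. By Lemma~\ref{excision}, one $\FF_Q$-torsor on $W'\setminus Z'$ restricts to all these local torsors. Let $U''$ be a connected component of its restriction to $U'$, with corresponding $W''$ and $Z''$.

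The torsor has a section over $W''\setminus Z''$. So for each $w''\in Z''$ there are $r\in O_{w''}[1/x]$ and $s\in O_{w''}[1/y]$ with
\[
r+s=\kappa,\qquad r^Q=r+\kappa\sigma^{-1}.
\]
Then $r^Q\beta\in J_y$ and $r\lambda\sigma=\xi\sigma-s\lambda\sigma\in J_x$. Using the second identity of \eqref{frobenius}, we compute modulo $J_x+J_y$:
\[
(r\lambda)^Q\equiv(r+\kappa\sigma^{-1})(\lambda+\lambda\sigma)
=r\lambda+r\lambda\sigma+\xi\sigma^{-1}+\xi\equiv r\lambda+\xi .
\]
Since $\gamma^Q=\gamma$, it follows that $\gamma[\xi]=(\phi^e-1)[\gamma r\lambda]$. This lies in the image of $\phi-1$ on $H^1(T_{w''},\mathcal I)$.

By \eqref{artin_schreier}, the pullback of $\partial(\gamma\widetilde\xi)$ to $H^2(W''\setminus Z'',j_!\FF_q)$ restricts to zero on every $T_{w''}$. It is zero by Lemma~\ref{excision}. Restricting to $U''$ proves the proposition.
\end{proof}

\subsubsection{Nonvanishing}

\begin{lemma}\label{unbounded}
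No power of $t$ annihilates all the classes $\phi^e(\xi_U)$, $e\ge1$.
\end{lemma}

\begin{proof}
Write $O:=O_w$ and $O_0:=\OO^h_{W_0,w_0}$. Let $\overline\xi$ be the class of $\xi$ in
\[
H^2_w(\OO_W)=O[1/xy]/(O[1/x]+O[1/y]).
\]
By \eqref{valuations}, it is annihilated by $x$ and $y$.

We first show that $\overline\xi\ne0$. The extension $\Frac O/\Frac O_0$ is abelian of degree prime to $p$, and $\xi$ spans an eigenspace. If $\overline\xi=0$, then projecting to this eigenspace gives $g_1,g_2\in\Frac O_0$ with
\[
g_1+g_2=1,\qquad g_1\xi\in O[1/y],\qquad g_2\xi\in O[1/x].
\]
We have $\xi^{q-1}=(xy)^{-3}(x^2+xy^2+y^3)(y^2+x^2y+x^3)$, and the last two factors have order $2$ and distinct tangent lines. So $\xi$ has valuation less than $1$ over each height-one prime of $O_0$ not containing $xy$. It has negative valuation along $x=0$ and $y=0$. Hence $g_1\in xO_0[1/y]$ and $g_2\in yO_0[1/x]$. Their Laurent expansions have no constant term, which contradicts $g_1+g_2=1$.

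Next, set $N:=(q^e-1)/(q-1)$. Then $(xy)^N\xi^{q^e}=\xi\,(xy\Phi\Psi)^N$, and $xy\Phi\Psi-1$ is a sum of Laurent monomials of positive total degree. Any such monomial has a positive exponent, so its product with $\xi$ lies in $J_x$ or $J_y$. Thus
\begin{equation}\label{socle}
(xy)^N\phi^e(\overline\xi)=\overline\xi .
\end{equation}

It remains to pass from $w$ to $U$. Let $\mathfrak a\subseteq\OO_W$ be the ideal sheaf that equals $(x,y)$ at $w$ and is trivial elsewhere. The curve $E$ is Cohen--Macaulay, so the sheaf $\mathcal Hom(\mathfrak a,\OO_E)$ has no closed associated points. Since $\OO_E(-E)$ is ample, there is $n\ge0$ such that
\begin{equation}\label{negative}
\Hom(\mathfrak a,\OO_E(mE))=0\qquad\text{for all }m>n .
\end{equation}
Take $e$ so large that $N\ge n$, and let $\zeta\in H^1(W\setminus\{w\},\OO(nE))$ be the image of $t^{N-n}\phi^e(\widetilde\xi)$. Near $w$, multiplication by $t^n$ trivializes $\OO(nE)$. By \eqref{socle}, the image $\zeta_w\in H^2_w(\OO(nE))$ of $\zeta$ corresponds to a unit times $\overline\xi$. So $\zeta_w\ne0$ and $\mathfrak a\zeta_w=0$.

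Suppose that $\zeta|_U=0$, and set $\mathcal Q:=j_*\OO_U/\OO(nE)$. Since $j$ is affine, $\zeta$ is the boundary of a nonzero section $f\in H^0(W\setminus\{w\},\mathcal Q)$. Moreover, $H^0_w(\mathcal Q)=H^1_w(\OO(nE))=0$ and $H^1_w(\mathcal Q)=H^2_w(\OO(nE))$. The obstruction to extending $f$ across $w$ is $\pm\zeta_w$. Multiplication by $f$ therefore defines a nonzero homomorphism $\mathfrak a\to\mathcal Q$ on $W$. Its image lies in $\OO(mE)/\OO(nE)$ for a least $m>n$. This gives a nonzero map $\mathfrak a\to\OO_E(mE)$, contradicting \eqref{negative}.

Hence $t^{N-n}\phi^e(\xi_U)\ne0$ for all large $e$, and $N-n$ tends to infinity with $e$.
\end{proof}

\begin{proposition}\label{classes_survive}
There are only finitely many $\gamma\in k$ with $\partial(\gamma\xi_U)=0$.
\end{proposition}

\begin{proof}
The module $H^1(U,\OO_U)=H^2_\fm(A)$ is Artinian. The classes $\phi^e(\xi_U)$ are linearly independent over $k$. Otherwise they would span a finite-dimensional space, which is annihilated by a power of $t$, contrary to Lemma~\ref{unbounded}. Let $H$ be the quotient of $H^2_\fm(A)$ by the submodule of elements killed by a power of $\phi$. Then $\phi$ is injective on $H$, and the images of the $\phi^e(\xi_U)$ remain independent. Let $\mathfrak b$ be the annihilator of the image of $\xi_U$ in $H$. It is $\fm$-primary, so $V:=(0:_H\mathfrak b)$ is finite-dimensional over $k$.

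Suppose that $\partial(\gamma\xi_U)=0$. Then $\gamma\xi_U=\phi(h)-h$ for some $h\in H$. For $a\in\mathfrak b$ we get $\phi(ah)=a^qh$, and by iteration $\phi^e(ah)=a^{q^e}h$. This vanishes for large $e$, so $ah=0$. Thus $h\in V$.

Since $k$ is perfect, the twisted polynomial ring $k[\phi]$ is a left and right principal ideal domain. The submodule $k[\phi]V\subseteq H$ is finitely generated, so it is free modulo torsion. It contains $\xi_U$, which is not torsion. Hence some $k[\phi]$-linear map $k[\phi]V\to k[\phi]$, independent of $\gamma$, sends $\xi_U$ to a nonzero element $\sum_ia_i\phi^i$. The additive map $\sum b_i\phi^i\mapsto\sum b_i^{1/q^i}$ vanishes on $(\phi-1)k[\phi]$. Therefore
\[
\sum_i(\gamma a_i)^{1/q^i}=0 .
\]
A suitable $q$-power of the left side is a nonzero polynomial in $\gamma$, so there are finitely many solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro_example}]
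Consider the additive map $\overline\FF_p\to H^2(U,\FF_q)$ given by $\gamma\mapsto\partial(\gamma\xi_U)$. Its kernel is finite by Proposition~\ref{classes_survive}. Its image lies in $H^2(\pi_1(U),\FF_q)$ by Proposition~\ref{classes_die} and \eqref{hochschild}. So $H^2(\pi_1(U),\FF_q)$ is infinite, and hence so is $H^2(\pi_1(U),\FF_p)$. By Theorem~\ref{lubotzky}, $\pi_1(U)$ is not finitely presented.
\end{proof}

\end{document}
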